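# Universality of the scaling limits of non-Hermitian Wishart matrices with independent entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** A non-Hermitian Wishart matrix is the sample cross-covariance matrix of two correlated data sets. For Gaussian entries, its local eigenvalue statistics have been computed from exact determinantal and Pfaffian formulas. We prove that, away from the origin, these statistics do not depend on the distribution of the entries. The entries may be real, complex or quaternion, and may be discrete. They need only have bounded moments and match the Gaussian ones to second order. The result is uniform in the correlation parameter. In particular, all the bulk and edge limits obtained by Byun and Noda, complex and symplectic, at strong and at weak non-Hermiticity, are universal. The proof compares the two ensembles directly, removing the third moments by sign symmetry and the fourth moments by rotations and a logarithmic cutoff.

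## 1. Introduction and main results

### 1.1. Non-Hermitian Wishart matrices with independent entries

Let $\mathbb F\in\{\mathbb R,\mathbb C,\mathbb H\}$ and $\beta=\dim_{\mathbb R}\mathbb F$. We call a pair $e=(a,b)$ with $1\le a\le N$ and $1\le b\le M$ a *site*. An *ensemble* is an array of independent random vectors $\xi_e\in\mathbb F^2=\mathbb R^{2\beta}$ such that

$$\mathbb E\,\xi_e=0,\qquad \operatorname{Cov}(\xi_e)=I_{2\beta},\qquad \mathbb E|\xi_e|^m\le C_m\quad(m\ge1).\tag{1.1}$$

The constants $C_m$ are fixed and large enough to admit the standard Gaussian law. We write $\mathbb E^{\rm G}$ for the expectation when all $\xi_e$ are Gaussian. Define $N\times M$ matrices over $\mathbb F$ by $(P_{ab},Q_{ab})=\xi_{ab}/\sqrt{2\beta N}$. For $\tau\in[0,1]$, put

$$X=X_1X_2^*,\qquad X_{1}=\sqrt{1+\tau}\,P+\sqrt{1-\tau}\,Q,\qquad X_{2}=\sqrt{1+\tau}\,P-\sqrt{1-\tau}\,Q.\tag{1.2}$$

The entries $P_{ab}$ and $Q_{ab}$ are uncorrelated but may be dependent. Quaternions are represented by complex $2\times2$ matrices. Thus $X$ has $dN$ eigenvalues $\lambda_j$, where $d=2$ for $\mathbb H$ and $d=1$ otherwise. Given a centre $p\in\mathbb C$ and a scale $\ell\in\mathbb C\setminus\{0\}$, we study the point process

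$$\mu_N=\sum_{j=1}^{dN}\delta_{(\lambda_j-p)/\ell}.$$

The Gaussian ensembles are exactly solvable [Os04, Ak05, APS10]. When $M-N$ is fixed, their spectrum fills the ellipse $S$ with centre $2\tau$ and semi-axes $1\pm\tau^2$ [ABK21]. Following [AB10, AB23], Byun and Noda [BN24] completed the list of bulk and edge limits of the complex and symplectic ensembles. They treated both strong non-Hermiticity ($\tau<1$ fixed) and weak non-Hermiticity ($\tau\to1$). The limits agree with those of the elliptic Ginibre ensembles and are expected to be universal; see [FKS98, AP12]. Their derivation rests on planar Laguerre polynomials, which are available only for Gaussian entries.

The closest results for non-Gaussian entries are the following.

- On the **global** scale, the model (1.2) was studied in [BBD21, Ka26].
- For a **single i.i.d. matrix**, real or complex, Tao and Vu [TV15] proved local universality under four matching moments. Two moments were later shown to suffice at the edge [CES21] and in the bulk [MO23, Osm24, DY24].
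- For **products of independent square matrices**, real or complex, Kopel, O'Rourke and Vu [KOV20] proved bulk universality under four matching moments. This includes (1.2) with $\tau=0$, $M=N$ and independent factors.
- At **weak non-Hermiticity**, Osman [Osm23] proved bulk universality for $W_1+i\sqrt{t}\,W_2$, where $t=O(1/N)$ and $W_1,W_2$ are complex Wigner matrices with smooth densities. For invariant ensembles see [ACV18, Am26].

| Regime | Complex limit | Symplectic limit ($p$ real) | Earlier results for (1.2), non-Gaussian entries |
|---|---|---|---|
| Strong, bulk | GinUE bulk | GinSE bulk | $\tau=0$, four moments, $\mathbb F\ne\mathbb H$ [KOV20] |
| Strong, edge | GinUE edge | GinSE edge | none |
| Weak, bulk | Fyodorov–Khoruzhenko–Sommers | Kanzieper | none |
| Weak, edge | Bender | Akemann–Phillips | none |

*Table 1. The eight limits of [BN24] and the published universality results known to us. Theorem 1.3 covers all eight under (1.1).*

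### 1.2. Main results

The parameters $M,\tau,p,\ell$ may depend on $N$. We fix $c_0\in(0,1)$ and assume throughout that

$$c_0\le M/N\le c_0^{-1},\qquad c_0\le|p|\le c_0^{-1},\qquad\text{and, if }\mathbb F\ne\mathbb C,\quad \operatorname{Im}p=0\ \text{ or }\ |\operatorname{Im}p|\ge c_0.\tag{1.3}$$

Write $A=X_1$ and $B=X_2^*$, and set

$$L(z)=\begin{pmatrix}-z&A\\ B&-1\end{pmatrix},\qquad u_y(z)=\tfrac12\log\det\big(L(z)L(z)^*+y^2\big).$$

Then $u_0(z)=\log|\det(X-z)|$. Our first result compares $u_y$ with its Gaussian counterpart at a regularisation $y$ below $1/N$.

**Theorem 1.1 (Two-moment comparison of regularised determinants).** *For every $\kappa\in(0,1/20]$ there is $\delta>0$ such that the following holds with $\eta=N^{-1-\delta}$. Let $\omega_1,\dots,\omega_m$ be real signed measures on $\{\eta,2\eta\}\times\{|z-p|\le N^{-3\kappa}\}$, each of total mass zero and total variation at most $C_0$. Let $\Phi:\mathbb R^m\to\mathbb R$ be smooth, with derivatives of orders $0,\dots,9$ bounded by $C_0$. Put*

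$$\phi=\Phi(Z_1,\dots,Z_m),\qquad Z_i=\int u_y(z)\,d\omega_i(y,z).$$

*Then, for every ensemble and every $\tau\in[0,1]$,*

$$|\mathbb E\phi-\mathbb E^{\rm G}\phi|\le C(\log N)^{-1/2}.$$

*The constant $C$ depends only on $\kappa,m,c_0,C_0$ and the moment bounds.*

From this we deduce universality of the eigenvalues.

**Theorem 1.2 (Universality of local eigenvalue statistics).** *Let $c_0/N\le|\ell|\le N^{-c_0}$. Suppose that in the Gaussian ensemble $\mu_N(K)$ is tight for every compact $K\subset\mathbb C$. Then for every ensemble, all real $f_1,\dots,f_m\in C_c^\infty(\mathbb C)$ and all $\Phi\in C_b^\infty(\mathbb R^m)$,*

$$\mathbb E\,\Phi\big(\mu_N(f_1),\dots,\mu_N(f_m)\big)-\mathbb E^{\rm G}\,\Phi\big(\mu_N(f_1),\dots,\mu_N(f_m)\big)\longrightarrow0 .$$

*In particular, if $\mu_N$ converges in distribution in the Gaussian ensemble, it converges to the same point process in every ensemble.*

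The theorem does not distinguish between bulk and edge, or between strong, intermediate and weak non-Hermiticity. Together with [BN24] it gives the following unconditional statement.

**Theorem 1.3 (Bulk and edge limits at strong and weak non-Hermiticity).** *Fix $M-N\ge0$ and $c>0$, and consider one of the following regimes:*

- *(a) $\tau\in[0,1)$ is fixed, and $p\ne0$ is a fixed point of $\operatorname{int}S$ or of $\partial S$;*
- *(b) $\tau=1-c^2/N$, and $p\in(0,4)$ is fixed;*
- *(c) $\tau=1-c^2/(2N)^{1/3}$, and $p=(1+\tau)^2$.*

*Let $\ell=\mathbf n\sqrt{2(1-\tau^2)|p|/N}$, where $\mathbf n$ is the outward unit normal if $p\in\partial S$ and $\mathbf n=1$ otherwise. Then the following holds for every ensemble.*

- *(i)* **(Complex ensemble)** *For $\mathbb F=\mathbb C$, the process $\mu_N$ converges in distribution to the determinantal process of [BN24, Theorem 1.2, 1.3 or 1.4, respectively].*
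- *(ii)* **(Symplectic ensemble)** *For $\mathbb F=\mathbb H$ and real $p$, it converges in distribution to the Pfaffian process of the same theorem, with each point accompanied by its complex conjugate.*

For example, in the bulk in regime (a), the kernel in (i) is $e^{z\bar w-|z|^2/2-|w|^2/2}$ and the pre-kernel in (ii) is $\sqrt\pi\,e^{z^2+w^2}\operatorname{erf}(z-w)$.

To prove Theorem 1.1 we replace the entries one at a time, as in [TV15]. A $k$-th derivative of $\phi$ has size about $N^{-k/2}$ and there are about $N^2$ sites, which is why four matching moments are normally required. We show that the *expectations* of the third and fourth derivatives are $o(N^{-2})$.

A few rows and columns can be made Gaussian at little cost, so every ensemble is approximately invariant under orthogonal transformations of a few indices. Sign changes then remove the third derivatives, a gain related to that from unmatched indices in [SX22]. Rotations turn the fourth derivatives into first derivatives along polynomial vector fields.

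Such a field affects $\phi$ only through its action on the small singular directions of $AB-p$ and $BA-p$. Cutting it off over $\log N$ scales gives a field whose divergence has variance $O(1/\log N)$. This device comes from Mermin–Wagner arguments [MW66] and proofs of number rigidity [Gh15].

**Remark 1.4 (Scope).** We do not treat the singular point $p=0$. We prove convergence of point processes in distribution, not convergence of correlation functions. For $\mathbb F=\mathbb R$, the Gaussian tightness remains a hypothesis of Theorem 1.2. At $\tau=1$ that theorem is a fixed-energy universality statement for sample covariance matrices. Hermitian results of this type have been obtained through Dyson Brownian motion [BEYY16] and through loop equations (see [GHW26]); neither is used here.

**Organisation of the paper.** Section 2 contains bounds on the resolvent and on the derivatives of $\phi$. Theorem 1.1 is proved in Section 3. In Section 4 we remove the regularisation and prove Theorems 1.2 and 1.3.

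## 2. Preliminaries

### 2.1. Conventions and standard inequalities

All estimates are for large $N$ and are uniform over ensembles, over $\tau$, and over parameters satisfying (1.3). An event holds *with overwhelming probability* if its complement has probability $O(N^{-D})$ for every $D$.

We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the operator, trace and Hilbert–Schmidt norms, and $|\cdot|$ for the Euclidean norm of an array. The number of singular values of $Y$ in $[0,t]$ is $n_Y(t)$. The real components of $\xi$ are $N\times M$ matrices $\xi^\alpha$, $1\le\alpha\le2\beta$. We put $\partial_e^\alpha=\partial/\partial\xi_e^\alpha$ and $\nabla_e=(\partial_e^\alpha)_\alpha$.

We use three known facts.

- **(F1)** With overwhelming probability, $\|\xi^\alpha\|\le C\sqrt N$. This follows from [BvH16] after truncation.
- **(F2)** Let $h$ list the real coordinates of one row or column of $\xi$, and let the matrix $T$ be independent of $h$. For each $\epsilon>0$, with overwhelming probability, $|h^{\mathsf T}Th-\operatorname{Tr}T|\le N^\epsilon\|T\|_2$. This follows from Burkholder's inequality applied twice; cf. [EY17, Chapter 7].
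- **(F3)** If $q\ge0$ is a nonzero polynomial of degree at most $k$ in independent Gaussian variables, then $\mathbb P(q\le s\,\mathbb Eq)\le Ck\,s^{1/k}$, with $C$ absolute [CW01].

### 2.2. Resolvent bounds

Let

$$H=\begin{pmatrix}0&L(z)\\L(z)^*&0\end{pmatrix},\qquad G=G(z,y)=(H-iy)^{-1}.$$

We need only upper bounds on $G$, and these require no stability analysis. The first part of the proof adapts an argument of [ESY09].

**Proposition 2.1.** *Fix $\epsilon\in(0,1/2)$ and put $y_0=N^{-1+\epsilon}$. With overwhelming probability, the following hold for all $z$ with $c_0/2\le|z|\le2/c_0$:*

- *(i) $n_{L(z)}(t)\le CNt$ for all $t\ge y_0$;*
- *(ii) $\max_{i,j}|G_{ij}|+N^{-1}\|G\|_1\le C(y_0/y)\log^2N$ for all $0<y\le y_0$.*

*Proof.* By (F1) we may assume $\|A\|,\|B\|\le C$. First let $y\in[y_0,1]$ and put $v=N^{-1}\operatorname{Tr}\operatorname{Im}G$. We have

$$\operatorname{Im}G=y\operatorname{diag}\big((LL^*+y^2)^{-1},(L^*L+y^2)^{-1}\big),$$

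and the two halves have the same trace. Each half splits into a block labelled by the rows $a$ and a block labelled by the columns $b$. Let $v_1,\dots,v_4$ be the contributions of these four blocks to $v$.

Since $L(x,x')=(Ax'-zx,\,Bx-x')$ and $|z|\ge c_0/2$,

$$|x|^2+|x'|^2\le C\min(|x|^2,|x'|^2)+C|L(x,x')|^2 .$$

The same holds for $L^*$. Taking traces against $\operatorname{Im}G$ and using $H^2\operatorname{Im}G\le y$, we get

$$v\le C(v_i+y),\qquad i=1,\dots,4.\tag{2.1}$$

Now regard row labels and column labels as disjoint sets, and group the $2d$ coordinates carrying each label. The diagonal blocks $H_{aa}$ do not depend on $a$, and

$$H_{ab}=\begin{pmatrix}0&(X_1)_{ab}\\(X_2)_{ab}&0\end{pmatrix}.$$

For deterministic $T$, put $\mathcal S[T]=\mathbb E[H_{ab}TH_{ab}^*]$. This linear map does not depend on $(a,b)$ and has norm $O(1/N)$.

Let $G^{(a)}$ be the resolvent of $H$ with the label $a$ deleted, extended by zero. Then $G-G^{(a)}$ has rank at most $2d$, so $\|G-G^{(a)}\|_1\le C/y$. It follows that $\|G^{(a)}\|_2^2=y^{-1}\operatorname{Tr}\operatorname{Im}G^{(a)}\le CN(1+v)/y$. The Schur complement formula and (F2) give

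$$G_{aa}^{-1}=H_{aa}-iy-\sum_b\mathcal S[G_{bb}]+O\big(N^{-\epsilon/4}\sqrt{1+v}\big).\tag{2.2}$$

The analogous formula holds for $G_{bb}^{-1}$. By a net argument, both hold simultaneously in $z$, $y$ and the labels with overwhelming probability.

By (1.1), $\mathbb E[(X_i)_{ab}T(X_i)_{ab}^*]=(dN)^{-1}(\operatorname{Tr}T)I_d$ for every $d\times d$ matrix $T$. Hence $\operatorname{Im}\sum_b\mathcal S[G_{bb}]$ is diagonal, with entries $v_i/d$ coming from the two column blocks. If $v$ exceeded a large constant, (2.1) and (2.2) would give $-\operatorname{Im}G_{aa}^{-1}\ge cv$, and so $\|G_{aa}\|\le C/v$ for all $a$. Then (2.1) for a row block would give $v\le C(1/v+1)$, a contradiction. Thus $v\le C$. Since $n_L(y)\le Nyv$, this proves (i); the case $t\ge1$ is trivial.

By (i), $\|G\|_1\le CN\log N$ for $y\ge y_0$. The averages of $G_{aa}$ over $a$ and of $G_{bb}$ over $b$ are therefore $O(\log N)$. By (2.2), $G_{aa}^{-1}-G_{a'a'}^{-1}=O(N^{-\epsilon/4})$, and likewise for columns. If $m(y)$ is the largest norm of a diagonal block, it follows that

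$$m(y)\le C\log N+CN^{-\epsilon/4}m(y)^2.$$

As $m$ is continuous and $m(1)\le1$, we have $m(y)\le C\log N$ on $[y_0,1]$. Finally, for $y\le y_0$, functional calculus gives

$$(H^2+y^2)^{-1/2}\le C\,\frac{y_0}{y}\Big(1+\int_{y_0}^1\operatorname{Im}G(z,s)\,\frac{ds}s\Big).$$

The diagonal entries of the left side are thus $O((y_0/y)\log^2N)$. The Cauchy–Schwarz inequality in an eigenbasis of $H$ yields (ii). ∎

### 2.3. Derivatives of $\phi$

From now on $\delta$ is a sufficiently small absolute multiple of $\kappa$. We write $O_\delta(\Lambda)$ for $O(N^{C\delta}\Lambda)$ with $C$ absolute. Let $\Omega$ be the event that $\max_e|\xi_e|\le N^\delta$ and that (F1) and Proposition 2.1 hold, with $\epsilon=\delta/10$. On $\Omega$,

$$\max_{i,j}|G_{ij}(z,y)|+N^{-1}\|G(z,y)\|_1\le N^{2\delta},\qquad y\in\{\eta,2\eta\}.\tag{2.3}$$

A *neighbour* of $\xi\in\Omega$ is an array obtained by changing at most three sites to values of modulus at most $N^\delta$. This changes boundedly many entries of $H$, each by $O(N^{-1/2+\delta})$. By the resolvent identity, $\max|G_{ij}|\le2N^{2\delta}$ at every neighbour.

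Since $u_y=\frac12\log|\det(H-iy)|$, its $k$-th derivatives are bounded combinations of terms $\operatorname{Re}\operatorname{Tr}(G\,\partial H\cdots G\,\partial H)$. Each $\partial H$ has boundedly many nonzero entries, of size $O(N^{-1/2})$. Therefore, on $\Omega$ and at its neighbours,

$$\nabla_{e_1}\cdots\nabla_{e_k}\phi=O_\delta(N^{-k/2}),\qquad 0\le k\le9.\tag{2.4}$$

Every function in this section and the next is bounded, together with its derivatives, by a polynomial in $N$ and $|\xi|$. The complement of $\Omega$ thus contributes $O(N^{-D})$ to expectations, and we omit it. On $\Omega$, all Taylor remainders are evaluated at neighbours.

**Lemma 2.2.** *Let $g$ be a partial derivative of $\phi$ of order $k\le4$.*

- *(i) Changing the law at one site, subject to (1.1), changes $\mathbb Eg$ by $O_\delta(N^{-(k+3)/2})$. Setting one site to zero changes it by $O_\delta(N^{-(k+2)/2})$.*
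- *(ii) Let $e_1,\dots,e_j$ be distinct sites, $j\le3$. If each $\psi_i$ is a fixed polynomial in $\xi_{e_i}$ with mean zero, then $\mathbb E[\psi_1\cdots\psi_j\,g]=O_\delta(N^{-(k+j)/2})$. Moreover,*

$$\mathbb E\big[\xi_{e_1}^{\alpha_1}\cdots\xi_{e_j}^{\alpha_j}\,g\big]=\mathbb E\big[\partial_{e_1}^{\alpha_1}\cdots\partial_{e_j}^{\alpha_j}g\big]+O_\delta(N^{-(k+j+1)/2}).$$

*Proof.* Part (i) is Taylor's formula at $\xi_e=0$, with (1.1) and (2.4). In (ii) we may replace $g$ by $g-g|_{\xi_{e_i}=0}$ for each $i$ in turn. The result is an integral of $\nabla_{e_1}\cdots\nabla_{e_j}g$ applied to $\xi_{e_1}\otimes\dots\otimes\xi_{e_j}$, which gives the first bound. For the second, freeze this derivative at $\xi_{e_1}=\dots=\xi_{e_j}=0$, at the cost of one more derivative, and use (1.1). ∎

We also use the following invariance. For real orthogonal matrices $O$ and $O'$,

$$\phi(O\xi O')=\phi(\xi),\tag{2.5}$$

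because this transformation conjugates $L(z)$ by a unitary matrix.

## 3. Comparison of regularised determinants

In this section we prove Theorem 1.1.

### 3.1. Derivatives along polynomial vector fields

Let $I=\{a:a>N/2\}$, and let $\mathbf 1_I$ be the corresponding coordinate projection. Fix $\alpha_1,\dots,\alpha_4$. Let $V_1$ and $V_3$ be the vector fields whose only nonzero component is the $\alpha_4$-th, given by

$$V_1^{\alpha_4}=N^{-1}\mathbf 1_I\,\xi^{\alpha_3},\qquad V_3^{\alpha_4}=N^{-2}\,\mathbf 1_I\,\xi^{\alpha_3}(\xi^{\alpha_1})^{\mathsf T}\mathbf 1_{I^c}\,\xi^{\alpha_2}.$$

For $N^{1-\kappa/10}\le k\le N/2$, put

$$F_k=(kM)^{-1/2}\sum_{c\le k}\sum_b\big(\xi_{cb}^{\alpha_1}\xi_{cb}^{\alpha_2}-\mathbf 1_{\alpha_1=\alpha_2}\big).$$

**Proposition 3.1.** *For $V\in\{V_1,V_3\}$, $F\in\{1,F_k\}$ and every ensemble,*

$$|\mathbb E[F\,V\cdot\nabla\phi]|\le C(\log N)^{-1/2}.$$

*Proof.* All moments of $F$ are bounded, and $\mathbb E|\nabla F|^2\le C$. We add the condition $|F|\le N^\delta$ to $\Omega$. We view $V$ as a pair of $N\times M$ matrices over $\mathbb F$. On $\Omega$ and at its neighbours, $\|V\|\le CN^{-1/2}$.

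**Step 1: the cutoff.** Let $q(x)=x-p$ if $\mathbb F=\mathbb C$ or $p$ is real, and $q(x)=(x-p)(x-\bar p)$ otherwise. Then $Y=q(BA)$ and $Y'=q(AB)$ are matrices over $\mathbb F$. We have

$$L(z)(x,Bx)=\big((AB-z)x,\,0\big),\qquad L(z)(Ax'/z,\,x')=\big(0,\,(BA-z)x'/z\big).$$

By the min–max principle, $n_{AB-z}(t)$ and $n_{BA-z}(t)$ are at most $n_{L(z)}(Ct)$. For quadratic $q$, the partial fraction expansion of $1/q$ and Weyl's inequality give $n_Y(t)\le n_{BA-p}(Ct)+n_{BA-\bar p}(Ct)$, and likewise for $Y'$. Here we use $|\operatorname{Im}p|\ge c_0$, and non-invertible matrices are handled by continuity. So on $\Omega$, Proposition 2.1(i) gives

$$\operatorname{Tr}(Y^*Y+t^2)^{-1}\le CN/t,\qquad t\ge N^{-2\kappa},\tag{3.1}$$

and the same for $Y'$.

Set $J=\lfloor\kappa\log_2N\rfloor$, $t_j=2^{-j}N^{-\kappa}$, and

$$\Gamma_j=(Y^*Y+t_j^2)^{-1},\qquad \Pi=\frac1J\sum_{j=1}^Jt_j^2\,\Gamma_j .$$

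Define $\Pi'$ from $Y'$ in the same way. Both are Hermitian matrices over $\mathbb F$ lying between $0$ and $1$, and on $\Omega$ their traces are at most $CN^{1-\kappa}$. We split

$$V=V^\circ+W,\qquad V^\circ=(1-\Pi')V(1-\Pi),\qquad W=\Pi'V+(1-\Pi')V\Pi .$$

**Step 2: the field $V^\circ$ barely moves $\phi$.** We have $1-\Pi=J^{-1}\sum_j\Gamma_jY^*Y$ and $\|\Gamma_jY^*\|\le N^{2\kappa}$, and likewise for $\Pi'$. The derivative of $A$ along $V^\circ$ has the right factor $1-\Pi$, and that of $B$ has the right factor $1-\Pi'$. These derivatives therefore have the form

$$\dot A=D_1(BA-p),\qquad \dot B=D_2(AB-p),\qquad \|D_i\|\le CN^{-1+2\kappa}.$$

Multiplying out shows that

$$\dot L=D\,L(p),\qquad D=\begin{pmatrix}D_1B&pD_1\\D_2&D_2A\end{pmatrix}.$$

With $L=L(z)$ and $\|L(p)-L\|=|z-p|$, we obtain

$$\dot u_y(z)=\operatorname{Re}\operatorname{Tr}\big[\dot L\,L^*(LL^*+y^2)^{-1}\big]=\operatorname{Re}\operatorname{Tr}D+O\big(\|D\|\,(y+|z-p|)\,\|G\|_1\big).$$

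The first term does not depend on $(y,z)$, and each $\omega_i$ has total mass zero. By (2.3),

$$V^\circ\cdot\nabla\phi=O_\delta(N^{-\kappa}).\tag{3.2}$$

**Step 3: bounds on $W$.** We claim that on $\Omega$,

$$|W|^2\le CN^{-\kappa},\qquad \sum_e|\nabla_eW|^2\le \frac CJ,\qquad \sum_e|\nabla_eW_e|\le CN^{1-\kappa/2},\tag{3.3}$$

and that on $\Omega$ and at its neighbours,

$$|\nabla_e^2W|\le CN^{-3/2+4\kappa}.\tag{3.4}$$

The first bound in (3.3) follows from $|W|\le C\|V\|(\|\Pi\|_2+\|\Pi'\|_2)$. For a coordinate derivative $\partial$ at the site $e$,

$$\partial W=(\partial\Pi')V(1-\Pi)+(1-\Pi')V\,\partial\Pi+\Pi'\,\partial V+(1-\Pi')(\partial V)\Pi,\tag{3.5}$$

$$\partial\Pi=-\frac1J\sum_jt_j^2\,\Gamma_jY^*(\partial Y)\Gamma_j+\text{adjoint}.$$

The matrices $N\,\partial V$ and $\sqrt N\,\partial Y$ are sums of boundedly many terms $K_1EK_2$. Here $E$ is a matrix unit in the block $e$ or in its transpose, and $K_1,K_2$ have bounded norm and do not depend on $e$. Summing over all matrix units, for any matrices $K_j,K_j'$,

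$$\sum_E\Big\|\sum_jK_jEK_j'\Big\|_2^2=\sum_{i,j}\operatorname{Tr}(K_i^*K_j)\operatorname{Tr}(K_j'K_i'^*).$$

Hence the last two terms of (3.5) contribute $O(N^{-\kappa})$ to $\sum_e|\nabla_eW|^2$. The second term contributes at most

$$\frac{C}{N^2J^2}\sum_{i,j}t_i^2t_j^2\operatorname{Tr}(Y^*Y\Gamma_i\Gamma_j)\operatorname{Tr}(\Gamma_i\Gamma_j).$$

If $t_j\le t_i$, then by (3.1) the two traces are at most $CN/t_i$ and $CN/(t_i^2t_j)$. The summand is thus at most $CN^22^{-|i-j|}$, and the contribution is $O(1/J)$. The first term of (3.5) is treated in the same way. This proves the second bound in (3.3).

For the third, observe that $\sum_e|(K_1EK_2)_e|\le C\|K_1\|_1\|K_2\|_1$ for arbitrary $K_1,K_2$. Indeed, if $E$ lies in the block $e$, only diagonal blocks of $K_1$ and $K_2$ occur. If $E$ lies in the transposed block, Cauchy–Schwarz gives the bound $C\|K_1\|_2\|K_2\|_2$. By (3.1),

$$t_j^2\,\|\Gamma_jY^*\|_1\|\Gamma_j\|_1\le Ct_j^2\sqrt{N\operatorname{Tr}\Gamma_j}\,\operatorname{Tr}\Gamma_j\le CN^2\sqrt{t_j}.$$

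Also $N(\|\Pi\|_1+\|\Pi'\|_1)\le CN^{2-\kappa}$. Every term of (3.5) carries a factor $N^{-1}$, so the third bound follows.

Finally, $\|Y\Gamma_j^{1/2}\|\le1$ and $\|\Gamma_j^{1/2}\|\le1/t_j$. For $i=1,2$, these give $\|\partial^i\Pi\|_2\le C(N^{-1/2+2\kappa})^i$, and likewise for $\Pi'$. Also $\|\partial^iV\|_2\le CN^{-(1+i)/2}$. The Leibniz rule yields (3.4).

**Step 4: integration by parts.** Put $g=F\phi$. On $\Omega$ and at its neighbours, $\nabla_e^2g=O_\delta(N^{-1+\kappa/10})$. By (3.2), (3.3) and $\mathbb E|\nabla F|^2\le C$,

$$\mathbb E[F\,V\cdot\nabla\phi]=\mathbb E[W\cdot\nabla g]+O_\delta(N^{-\kappa/2}).\tag{3.6}$$

Let $\mathbb E_e$ denote integration over $\xi_e$, and set

$$U_e=\mathbb E_eW_e,\qquad \Theta=\sum_e\xi_e\cdot U_e .$$

Since $U_e$ does not depend on $\xi_e$, Taylor's formula gives

$$\mathbb E[g\,\xi_e\cdot U_e]=\mathbb E[\nabla_eg\cdot U_e]+O_\delta\big(N^{-1+\kappa/10}\,\mathbb E|W_e|\big).$$

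Let a tilde indicate that $\xi_e$ has been replaced by an independent copy. Then, using (3.4),

$$\begin{aligned}\mathbb E[\nabla_eg\cdot(W_e-U_e)]&=\tfrac12\,\mathbb E\big[(\nabla_eg-\widetilde{\nabla_eg})\cdot(W_e-\widetilde W_e)\big]\\&=O_\delta\Big(N^{-1+\kappa/10}\big(\mathbb E|\nabla_eW_e|+N^{-3/2+4\kappa}\big)\Big).\end{aligned}$$

We sum over $e$, using $\sum_e|W_e|\le CN|W|$, (3.3) and $\kappa\le1/20$. This gives

$$\mathbb E[W\cdot\nabla g]=\mathbb E[g\,\Theta]+O_\delta(N^{-2\kappa/5}).\tag{3.7}$$

It remains to bound $\Theta$, which we do by a product-space version of the Skorokhod isometry. Write $\mathsf D_e=1-\mathbb E_e$. For $e\ne e'$,

$$\begin{aligned}\mathbb E[(\xi_e\cdot U_e)(\xi_{e'}\cdot U_{e'})]&=\mathbb E[(\xi_e\cdot \mathsf D_{e'}U_e)(\xi_{e'}\cdot \mathsf D_eU_{e'})]\\&\le\tfrac12\mathbb E|\mathsf D_{e'}U_e|^2+\tfrac12\mathbb E|\mathsf D_eU_{e'}|^2 .\end{aligned}$$

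The omitted terms in the first line vanish on integrating over $\xi_e$ or $\xi_{e'}$. The second line uses that $\mathsf D_{e'}U_e$ is independent of $\xi_e$. By Jensen's inequality,

$$\mathbb E\Theta^2\le\mathbb E|W|^2+\sum_e\mathbb E|\mathsf D_eW|^2 .$$

Now $\mathbb E|\mathsf D_eW|^2$ is at most the mean square of $W-W|_{\xi_e=0}$. Expanding at $\xi_e=0$, and using (3.4) to move the gradient back to $\xi$, bounds this by $4\,\mathbb E|\nabla_eW|^2+O_\delta(N^{-3+8\kappa})$. Thus $\mathbb E\Theta^2\le C/J$ by (3.3). Since $\mathbb Eg^2\le C$, the proposition follows from (3.6), (3.7) and Cauchy–Schwarz. ∎

### 3.2. Third and fourth derivatives at one site

**Lemma 3.2.** *If $\xi_e$ is Gaussian, then $\mathbb E\,\nabla_e^3\phi=O_\delta(N^{-5/2})$.*

*Proof.* Let $e=(a,b)$, and let $g$ be a component of $\nabla_e^3\phi$. By (2.5), $g$ changes sign when row $a$ changes sign, and also when column $b$ does. Let $\rho$ and $\rho'$ be the laws of row $a$ and column $b$ with the site $e$ removed. Let $\check\rho$ and $\check\rho'$ be their reflections, and let $\rho''$ be the law of the remaining sites. As $\xi_e$ is symmetric,

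$$4\,\mathbb Eg=\int g\;d\big[(\rho-\check\rho)\otimes(\rho'-\check\rho')\otimes\rho''\big].$$

Telescope both differences site by site. This gives $O(N^2)$ terms. Each has, at two distinct sites $e_1$ and $e_2$, a difference of laws that annihilates polynomials of degree at most two. In such a term we may replace $g$ by its third-order Taylor remainder in both $\xi_{e_1}$ and $\xi_{e_2}$. This remainder is $O_\delta(N^{-9/2})$ by (2.4). ∎

**Lemma 3.3.** *Suppose that the first $k$ rows are Gaussian, where $N^{1-\kappa/10}\le k\le N/2$. Then, for every site $e$,*

$$|\mathbb E\,\nabla_e^4\phi|\le CN^{-2}\sqrt{N/k}\;(\log N)^{-1/2}.$$

*Proof.* By Lemma 2.2(i), making boundedly many rows and columns Gaussian changes the expectation of any fourth derivative by $O_\delta(N^{-5/2})$. After this change, (2.5) shows that the tensor $\mathbb E\nabla^4\phi$ is exactly invariant under orthogonal transformations of those rows, and separately of those columns.

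A rotation-invariant $4$-tensor on $\mathbb R^2$ satisfies

$$t_{1111}=t_{2211}+t_{2121}+t_{2112},$$

as one sees by differentiating $t_{2111}$ along rotations. Apply this identity in the row indices and then in the column indices. Up to $O_\delta(N^{-5/2})$, each component of $\mathbb E\nabla_e^4\phi$ becomes a sum of nine terms. After relabelling, each term has one of the forms

$$T_1=\mathbb E\big[\partial_{cb}^{\alpha_1}\partial_{cb}^{\alpha_2}\partial_{ab'}^{\alpha_3}\partial_{ab'}^{\alpha_4}\phi\big],\qquad T_2=\mathbb E\big[\partial_{cb}^{\alpha_1}\partial_{cb'}^{\alpha_2}\partial_{ab}^{\alpha_3}\partial_{ab'}^{\alpha_4}\phi\big],$$

where $a\ne c$, $b\ne b'$, and the expectations are in the original ensemble. The same argument with permutations shows that, up to $O_\delta(N^{-5/2})$, these quantities do not depend on the choice of $a\ne c$ and $b\ne b'$. We may therefore average over the indices.

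*The term $T_2$.* Average over $a\in I$, $c\notin I$ and $b\ne b'$. The number of such choices is of order $N^4$. By Lemma 2.2(ii), each summand equals

$$\mathbb E\big[\xi_{ab}^{\alpha_3}\xi_{cb}^{\alpha_1}\xi_{cb'}^{\alpha_2}\,\partial_{ab'}^{\alpha_4}\phi\big]+O_\delta(N^{-5/2}).$$

If the terms $b=b'$ are included, these expectations sum to $N^2\,\mathbb E[V_3\cdot\nabla\phi]$. By the first part of Lemma 2.2(ii), the terms $b=b'$ sum to

$$\mathbf 1_{\alpha_1=\alpha_2}\,|I^c|\,N\,\mathbb E[V_1\cdot\nabla\phi]+O_\delta(N^{3/2}).$$

Proposition 3.1 gives $|T_2|\le CN^{-2}(\log N)^{-1/2}$.

*The term $T_1$.* Average over $a\in I$, $c\le k$ and all $b,b'$. By (2.4), the terms $b=b'$ contribute $O_\delta(N^{-3})$. Gaussian integration by parts replaces $\partial_{cb}^{\alpha_1}\partial_{cb}^{\alpha_2}$ exactly by the factor $\xi_{cb}^{\alpha_1}\xi_{cb}^{\alpha_2}-\mathbf 1_{\alpha_1=\alpha_2}$. Hence

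$$T_1=\frac1{|I|M\sqrt{kM}}\sum_{a\in I}\sum_{b'}\mathbb E\big[F_k\,\partial_{ab'}^{\alpha_3}\partial_{ab'}^{\alpha_4}\phi\big]+O_\delta(N^{-5/2}).$$

The factor $F_k$ does not depend on $\xi_{ab'}$. As in Lemma 2.2(ii), we may replace $\partial_{ab'}^{\alpha_3}$ by $\xi_{ab'}^{\alpha_3}$, with error $O_\delta(N^{-3/2})$ per term. The double sum then becomes $N\,\mathbb E[F_kV_1\cdot\nabla\phi]+O_\delta(N^{1/2})$. Proposition 3.1 gives the stated bound. ∎

### 3.3. Proof of Theorem 1.1

Replace the sites by Gaussian ones, one at a time and row by row. At the site $e$, expand $\phi$ to fourth order about $\xi_e=0$. The terms of order at most two cancel by (1.1). By (2.4) and Lemma 2.2(i), the change in $\mathbb E\phi$ is at most

$$C|\mathbb E\nabla_e^3\phi|+C|\mathbb E\nabla_e^4\phi|+O_\delta(N^{-5/2}),$$

where the expectations are taken just after the replacement.

Lemma 3.2 controls the first term. For the second, we use (2.4) in the first $2N^{1-\kappa/10}$ rows. In each later row $a$ we use Lemma 3.3 with $k=\min(a-1,\lfloor N/2\rfloor)$. The total change is at most

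$$O_\delta(N^{-1/2})+O_\delta(N^{-\kappa/10})+\frac{C}{N\sqrt{\log N}}\sum_{a=1}^N\sqrt{N/a}\ \le\ \frac C{\sqrt{\log N}}.\qquad∎$$

## 4. Scaling limits of the eigenvalues

Take $\kappa=\min(c_0/4,1/20)$, and write $z=p+\ell w$ and $\mathbb D_r=\{|w|<r\}$. For fixed $r$ and large $N$, this window lies in the disc of Theorem 1.1.

We have $\mu_N=\frac1{2\pi}\Delta_wu_0$, and we define $\mu_N^\eta=\frac1{2\pi}\Delta_wu_\eta$. By the Cauchy–Binet formula, $\det(LL^*+\eta^2)$ is a sum of squared moduli of polynomials in $z$. So $u_\eta$ is subharmonic and $\mu_N^\eta$ is a positive measure. With $\sigma_i$ the singular values of $L(z)$, put

$$\mathcal E(w)=u_\eta(z)-u_0(z)=\frac12\sum_i\log\Big(1+\frac{\eta^2}{\sigma_i^2}\Big)\ge0 .$$

Then

$$\mu_N^\eta(f)-\mu_N(f)=\frac1{2\pi}\int\mathcal E\,\Delta f\,d^2w.\tag{4.1}$$

We estimate $\mathcal E$ directly only in the Gaussian case. For general entries, subharmonicity takes the place of a least singular value bound.

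### 4.1. The Gaussian ensemble

**Lemma 4.1.** *In the Gaussian ensemble, $\int_{\mathbb D_r}\mathcal E\,d^2w\to0$ in probability for every $r$.*

*Proof.* Fix a nonreal $z$ in the window. Put $\chi=\det(X-z)$, which is almost surely nonzero, and $R=R(z)=(X-z)^{-1}$. Let $\mathcal G$ be the gradient of $\chi$ in the real coordinates of $\xi$ that belong to $P$, divided by $\chi$. We regard $\mathcal G$ as a matrix with $N$ rows $\mathcal G_a$.

As a function of the first row of $P$, the polynomial $\chi=\pm\det L(z)$ has degree at most $2d\le4$. Let $\mathbb E_1$ and $\nabla_1$ refer to that row. The Hermite expansion gives $\mathbb E_1|\nabla_1\chi|^2\le4\,\mathbb E_1|\chi|^2$. Markov's inequality and (F3), applied to $|\chi|^2$ with $s=t^{-8/9}$, yield

$$\mathbb P(|\mathcal G_1|^2>t)\le Ct^{-1/9}.$$

We pass from one row to all rows by rotation invariance, as in [SST06]. If $\theta$ is an independent uniform unit vector in $\mathbb R^N$, then $\theta^{\mathsf T}\mathcal G$ has the law of $\mathcal G_1$. Given $\mathcal G$, the Paley–Zygmund inequality shows that $|\theta^{\mathsf T}\mathcal G|^2\ge|\mathcal G|^2/(2N)$ with probability at least $1/12$. Hence $\mathbb P(|\mathcal G|^2>Nt)\le Ct^{-1/9}$, and so

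$$\mathbb E^{\rm G}\big(|\mathcal G|/\sqrt N\big)^{1/5}\le C.\tag{4.2}$$

The entries of $\mathcal G$ are $\gamma\,(\operatorname{Tr}BRE+\operatorname{Tr}RAE^*)$, where $\gamma^2=(1+\tau)/(2\beta N)$ and $E$ runs over the standard real basis of $\mathbb F^{N\times M}$. For $\mathbb F=\mathbb C$, the cross terms in $|\mathcal G|^2$ cancel between $E$ and $iE$.

For $\mathbb F\ne\mathbb C$, the matrices $E/\sqrt d$ form an orthonormal basis of the complex $dN\times dM$ matrices, and $\overline{\operatorname{Tr}R(z)AE^*}=\operatorname{Tr}R(\bar z)AE^*$. By Parseval's identity, the cross terms sum to

$$2d\operatorname{Tr}\big(R(z)R(\bar z)X\big)=2d\,\frac{\operatorname{Im}(z\operatorname{Tr}R)}{\operatorname{Im}z}.$$

In all three cases, therefore,

$$\|RA\|_2^2\le CN|\mathcal G|^2+C\,\frac{|\operatorname{Tr}R|}{|\operatorname{Im}z|}.\tag{4.3}$$

Now work on $\Omega$, with $\epsilon=\delta/10$, and put $x=\|L^{-1}\|_2$. The identities

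$$L^{-1}=\begin{pmatrix}R&RA\\BR&BRA-1\end{pmatrix},\qquad zR=RAB-1$$

give $x^2\le C(\|RA\|_2^2+N)$. By Proposition 2.1(i), at most $CN^\epsilon$ singular values lie below $y_0$, and the others satisfy $\sum\sigma_i^{-1}\le CN\log N$ and $\sum\sigma_i^{-2}\le CN^2$. Thus $|\operatorname{Tr}R|\le\|L^{-1}\|_1\le CN^\epsilon(N+x)$. Inserting this in (4.3) and solving for $x$,

$$x\le C\sqrt N\,|\mathcal G|+CN^{1+\epsilon}\Lambda,\qquad\Lambda=1+\frac1{N|\operatorname{Im}z|}.$$

The same splitting of the singular values, with $\log(1+s^2)\le Cs^{1/5}$, gives $\mathcal E\le CN^\epsilon(\eta x)^{1/5}+C\eta^2N^2$. By (4.2),

$$\mathbb E^{\rm G}[\mathcal E(w)\mathbf 1_\Omega]\le CN^{-2\delta/25}\Lambda^{1/5}.$$

Since $|\ell|\ge c_0/N$, the integral of $\Lambda^{1/5}$ over $\mathbb D_r$ is bounded. The lemma follows. ∎

### 4.2. Proof of Theorem 1.2

For $f\in C_c^\infty(\mathbb C)$, the variable $\mu_N^\eta(f)=\frac1{2\pi}\int u_\eta\,\Delta f\,d^2w$ has the form required in Theorem 1.1. By that theorem and (4.1), it suffices to prove, for every ensemble and every $r$, that

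$$\int_{\mathbb D_r}\mathcal E\,d^2w\longrightarrow0\quad\text{in probability}.\tag{4.4}$$

**Tightness of $\mu_N^\eta$.** In the Gaussian ensemble, $\mu_N^\eta(f)$ is tight by the hypothesis, (4.1) and Lemma 4.1. Apply Theorem 1.1 with $f\ge\mathbf 1_{\mathbb D_{2r}}$ and smooth step functions $\Phi$. It shows that $\mu_N^\eta(\mathbb D_{2r})$ is tight in every ensemble.

**Convergence of $\mathcal E$ in measure.** Consider

$$Z_w=u_{2\eta}(z)-u_\eta(z)=\frac12\sum_i\log(1+3s_i),\qquad s_i=\frac{\eta^2}{\sigma_i^2+\eta^2}.$$

Since $\mathcal E(w)=-\frac12\sum_i\log(1-s_i)$, we have $0\le Z_w\le3\,\mathcal E(w)$. Conversely, $\mathcal E(w)\le2Z_w$ whenever $Z_w\le1/4$.

By Lemma 4.1, for each $t>0$ the Gaussian expectation of the area of $\{w\in\mathbb D_r:Z_w>t\}$ tends to zero. Theorem 1.1 applies to $Z_w$ uniformly in $w$, so the same holds in every ensemble. Hence, for each $t>0$,

$$\operatorname{area}\{w\in\mathbb D_r:\mathcal E(w)>t\}\longrightarrow0\quad\text{in probability}.\tag{4.5}$$

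**Uniform integrability.** Let $g\ge0$ be the Green potential of $\mu_N^\eta$ in $\mathbb D_{2r}$, so that $-\Delta g=2\pi\mu_N^\eta$. Then $h=\mathcal E+g$ is nonnegative and satisfies $-\Delta h=2\pi\mu_N\ge0$.

By the Riesz decomposition, $h$ is the Green potential of $\mu_N|_{\mathbb D_{3r/2}}$ plus a nonnegative function that is harmonic in $\mathbb D_{3r/2}$. On $\mathbb D_{3r/2}\times\mathbb D_{3r/2}$, the Green function of $\mathbb D_{2r}$ has a positive lower bound and is uniformly square integrable in each variable. Together with Harnack's inequality, this gives

$$\|h\|_{L^2(\mathbb D_r)}\le C_r\inf_{\mathbb D_r}h .$$

By (4.5), with probability tending to one, $\mathcal E\le1$ on at least half of $\mathbb D_r$. The average of $g$ over that set is at most $C_r\,\mu_N^\eta(\mathbb D_{2r})$. On this event,

$$\|\mathcal E\|_{L^2(\mathbb D_r)}\le C_r\big(1+\mu_N^\eta(\mathbb D_{2r})\big),$$

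so $\|\mathcal E\|_{L^2(\mathbb D_r)}$ is tight. Finally,

$$\int_{\mathbb D_r}\mathcal E\,d^2w\le\pi r^2t+\|\mathcal E\|_{L^2(\mathbb D_r)}\,\big(\operatorname{area}\{w\in\mathbb D_r:\mathcal E>t\}\big)^{1/2}.$$

With (4.5), and since $t>0$ is arbitrary, this proves (4.4).

The last assertion of the theorem holds because convergence in law of $\mu_N(f)$ for all $f\in C_c^\infty(\mathbb C)$ implies convergence in distribution in the vague topology. ∎

### 4.3. Proof of Theorem 1.3

In regimes (a), (b) and (c), the scale $|\ell|$ is of order $N^{-1/2}$, $N^{-1}$ and $N^{-2/3}$, respectively. In each case (1.3) holds for some $c_0$.

By [BN24, Theorems 1.2–1.4], the rescaled Gaussian $k$-point correlation functions converge locally uniformly, for every $k$, to determinants or Pfaffians of locally bounded kernels. By Hadamard's inequality, these limits are at most $C^kk^{k/2}$ on a compact set. The moments of $\mu_N(f)$ therefore converge to a sequence bounded by $(Ck)^k$, which satisfies Carleman's condition. So the Gaussian point processes converge in distribution.

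In the symplectic case, the process of [BN24] contains one eigenvalue from each conjugate pair. Since $p$ and $\ell$ are real, $\mu_N$ is obtained from it by adding the conjugate points. Theorem 1.2 now gives the result. ∎
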